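\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\ind}[1]{\mathbf{1}\{#1\}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\WELF}{\mathrm{WELF}}
\newcommand{\Gh}{\widehat G}

\begin{document}
\title{A Tight Welfare Guarantee for Multi-Unit First-Price Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a first-price auction of any number of identical units, to unit-demand agents with independent values, obtains at least $1-1/e^2\approx .8647$ of the optimal welfare in every Bayes-Nash equilibrium. The same holds for first-price position auctions with log-concave weights. For a single item, \citet{HTW18} proved a guarantee of $.743$, and \citet{JL23} showed that the exact answer is $1-1/e^2$, so our constant is optimal for the class. With two or more units or positions, the best general guarantee had remained $1-1/e\approx .63$. We also show that unit demand is necessary: with three units and decreasing marginal values, equilibrium welfare can fall strictly below $1-1/e^2$ of the optimum.
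\end{abstract}

\section{Introduction}

Agents in a first-price auction shade their bids by different amounts, so goods can go to the wrong agents. For a single item, the worst-case cost of this is now known. Smoothness guarantees a $(1-1/e)$-fraction of the optimal welfare \citep{ST13}. \citet{HTW18} used the independence of values to raise the guarantee to $.743$, and \citet{JL23} found the exact constant, $1-1/e^2$.

Many first-price auctions have several winners. In the \emph{$k$-unit auction}, the $k$ highest bidders each receive one unit and pay their bids. More generally, a \emph{position auction} has weights $1=\alpha_1\ge\alpha_2\ge\dots\ge0$. The $r$th highest bidder receives quantity $\alpha_r$ and pays $\alpha_r$ times their bid. The bound $1-1/e$ extends to these auctions \citep{dKMST13,HHT14}. The sharper single-item arguments do not extend directly, since they rely on the winning probability being a product of the opponents' bid distributions.

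We prove that the optimal single-item constant nevertheless survives. Call the weights \emph{log-concave} if $\alpha_r^2\ge\alpha_{r-1}\alpha_{r+1}$ for all $r\ge2$. This covers the $k$-unit auction for every $k$, all auctions with two positions, and weights that decay linearly or geometrically over any number of positions.

\begin{theorem}\label{thm:main}
In a first-price position auction with log-concave weights and independent values, every Bayes-Nash equilibrium has expected welfare at least $1-1/e^2$ times the optimal welfare. In particular, this holds for the $k$-unit first-price auction for every $k\ge1$.
\end{theorem}

The theorem allows arbitrary value distributions with finite means, mixed strategies, overbidding, and any tie-breaking rule. By the single-item example of \citet{JL23}, the constant cannot be raised. The worst case over all $k$ is therefore exactly $1-1/e^2$.

The natural next conjecture is that the same bound holds when agents may want several units. We disprove it.

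\begin{theorem}\label{thm:multi}
There is a pay-as-bid auction of three units, among finitely many agents with independent valuations and nonincreasing marginal values, that has a Bayes-Nash equilibrium with expected welfare strictly less than $1-1/e^2$ times the optimal welfare.
\end{theorem}

We leave two questions open. We do not know whether Theorem~\ref{thm:main} holds for weights that are not log-concave, and we do not determine the exact constant for a fixed $k\ge2$.

\subsection{Approach}

We compare every agent with an \emph{outsider}, a hypothetical extra bidder who faces all of the equilibrium bids. Log-concavity implies that an agent who outbids the outsider must have a higher value than the outsider. This gives a single lower bound on the values of all winners in terms of their bids.

The main new step is to divide the lost welfare among the agents, and to show that each agent's part is at most $e^{-2}$ times that agent's own contribution to the optimal welfare. Fix a value $t$. Everyone who bids above the outsider's bid at value $t$ has value above $t$. Any other agent with value above $t$ is owed at most the \emph{smaller} of two quantities: the allocation from matching the outsider's bid, and the agent's efficient allocation. Taking this minimum removes the need to track which winner displaces which loser, or how prices are correlated with the efficient allocation. What remains is a one-dimensional integral inequality.

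For Theorem~\ref{thm:multi}, we perturb the worst single-item instance by adding rare agents who want one or two units. Their bids for a second unit compete more strongly with each other than with the highest-valued agent, and so can be supported by lower values.

\subsection{Structure}

Sections~\ref{sec:related} and~\ref{sec:prelims} cover earlier work and the model. Section~\ref{sec:warmup} introduces the outsider and the inequality that produces the constant $e^{-2}$. Section~\ref{sec:values} bounds the values of agents who outbid the outsider. Sections~\ref{sec:mainproof} and~\ref{sec:multi} prove the two theorems. Three routine proofs appear in the appendix.

\section{Related Work}\label{sec:related}

The single-item bound $1-1/e$ of \citet{ST13} is tight for correlated values \citep{S14}. \citet{HTW18} improved it for independent values by bounding the value, and not just the payment, of an agent who wins undeservedly. We follow the same plan. \citet{JL23} obtained $1-1/e^2$ through a sequence of reductions to a worst-case instance. Our outsider generalizes their pseudo bidder, and their worst-case instance is the starting point for Theorem~\ref{thm:multi}.

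The closest argument to ours is the recent short proof of the single-item bound by \citet{CJLT26}. They use the structural results of Jin and Lu to bound the loss by an integral, and then bound the integral with a potential function. Our Lemma~\ref{lem:integral} is a truncated form of their Lemma~6, and we claim no novelty for it. Our contribution to Theorem~\ref{thm:main} is the reduction of auctions with many winners to this inequality.

For several units, \citet{dKMST13} prove the guarantee $1-1/e$ for the pay-as-bid auction with nonincreasing marginal values. \citet{HHT14} obtain the same constant for position auctions. Efficiency in the large-market limit is shown by \citet{Sw99} and, for approximate equilibria as well, by \citet{HSV26}. The latter paper assumes bounded values and a lower bound on densities. It also reasons about an entering bidder, and it notes the difficulty of extending the Jin--Lu analysis to several units. Theorem~\ref{thm:main} complements these limit results, as it applies to every market size and all distributions.

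\section{Technical Preliminaries}\label{sec:prelims}

There are $n$ agents with independent values $v_i\ge0$ of finite mean. The weights $1=\alpha_1\ge\alpha_2\ge\dots\ge0$ are log-concave, and finitely many are nonzero. Agents submit bids $b_i\ge0$ and are ranked by bid. Ties are broken by any rule that depends only on the bids and on independent randomness. If agent $i$ has rank $r$, they receive $X_i=\alpha_r$ and obtain utility $(v_i-b_i)X_i$.

Strategies may be mixed, and the pairs $(v_i,b_i)$ are independent across agents. Let $\tilde x_i(b)$ be agent $i$'s expected allocation from bidding $b$. In a \emph{Bayes-Nash equilibrium}, $b_i$ almost surely maximizes $(v_i-b)\tilde x_i(b)$ over $b\ge0$. We fix an equilibrium through Section~\ref{sec:mainproof}.

Let $Y_i$ be agent $i$'s allocation when agents are ranked by value, with ties broken by index. Let $y_i(v)$ be its expectation when $v_i=v$. This function is nondecreasing. The equilibrium and optimal welfare are
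\[
\WELF=\sum_i\E[v_iX_i],\qquad \OPT=\sum_i\E[v_iY_i]=\sum_i\E[v_i\,y_i(v_i)].
\]

Let $B_i$ be the CDF of $b_i$. Let $N(b)$ count the agents who bid strictly above $b$, and let $N_i(b)$ count those other than $i$. Define
\[
x_i(b)=\E[\alpha_{1+N_i(b)}],\qquad G(b)=\E[\alpha_{1+N(b)}].
\]
These are the allocations that agent $i$ and the outsider would get from bidding $b$ and winning all ties. Both are nondecreasing and right-continuous. By independence,
\begin{equation}\label{eq:sandwich}
B_i(b)\,x_i(b)\le G(b)\le x_i(b).
\end{equation}
Let $\gamma=\inf\{b\ge0:G(b)>0\}$.

Call $(v,b)$ an \emph{equilibrium pair} of agent $i$ if $b$ is a best response at value $v$ and $B_i(b)>0$. Almost surely, $(v_i,b_i)$ is such a pair. Call the pair \emph{active} if $v>\gamma$. The following lemma, proved in the appendix, is all that we need about ties and monotonicity.

\begin{lemma}\label{lem:basic}
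Let $(v,b)$ be an equilibrium pair of agent $i$.
\begin{enumerate}
\item[(a)] If $\tilde x_i(b)>0$, then $v\ge b$. If $b>\gamma$, then the pair is active.
\item[(b)] If the pair is active, then $\gamma\le b<v$ and $\tilde x_i(b)=x_i(b)>0$. Moreover, $(v-b)x_i(b)\ge(v-c)x_i(c)$ for all $c\ge0$.
\item[(c)] If the pair is active and $(v',b')$ is an equilibrium pair of agent $i$ with $b'>b$, then $v'\ge v$.
\end{enumerate}
\end{lemma}

\section{Warmup: The Outsider and the Single-Item Constant}\label{sec:warmup}

An outsider with value $t>\gamma$ can obtain utility
\[
U(t)=\max_{b\ge0}\,(t-b)G(b)>0 .
\]
Since $G$ is upper semicontinuous, there is a largest maximizer $\beta(t)\in[\gamma,t)$. The function $\beta$ is nondecreasing, because a weak preference for the higher of two bids persists when the value increases.

Let $I$ be the open interval $(\gamma,\sup_t\beta(t))$, which may be empty. For $b\in I$, define the inverse bid function
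\[
\tau(b)=\inf\{t>\gamma:\beta(t)\ge b\}.
\]
It is nondecreasing, and $\tau(b)\ge b$. Every $t>\tau(b)$ satisfies $t-b\ge t-\beta(t)\ge U(t)\ge U(b)$, and hence
\begin{equation}\label{eq:gap}
\tau(b)-b\ge U(b)>0 .
\end{equation}

The curve $G$ need not be smooth, and the outsider may skip whole intervals of bids. We therefore iron it, in the spirit of \citet{M81}. For $b\in I$, set
\[
\Gh(b)=\frac{U(\tau(b))}{\tau(b)-b}.
\]
The ironed curve satisfies the outsider's first-order condition. The proof is in the appendix.

\begin{lemma}\label{lem:iron}
For $b\in I$ and $t>b$, we have $(t-b)\Gh(b)\le U(t)$. The function $\Gh$ is increasing and locally Lipschitz on $I$, and $\Gh'(b)=\Gh(b)/(\tau(b)-b)$ almost everywhere.
\end{lemma}

For $b\in I$, define
\[
\sigma(v,b)=\frac{v-\tau(b)}{v-b}\quad\text{if }v>\tau(b),\qquad \sigma(v,b)=0\quad\text{otherwise}.
\]
This quantity lies in $[0,1]$ and is nondecreasing in $v$.

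\begin{lemma}[cf.\ \citealp{CJLT26}, Lemma 6]\label{lem:integral}
For all $v,y\ge0$,
\[
\int_I\sigma(v,b)\,\Gh(b)\,\ind{\Gh(b)<y}\,db\le e^{-2}\,v\,y .
\]
\end{lemma}

\begin{proof}
Assume $v>0$. Define $\Gamma$ on $[0,(1-4e^{-2})v]$ parametrically by
\[
b=v\bigl(1-(1+s)^2e^{-2s}\bigr),\qquad \Gamma(b)=v\,s^2e^{-2s},\qquad s\in[0,1],
\]
and put $\Gamma(b)=e^{-2}v$ for larger $b<v$. On the first range,
\[
\Gamma'(b)=\frac{1-s}{1+s}=1-2\sqrt{\frac{\Gamma(b)}{v-b}} .
\]
On the second range, $\Gamma'(b)=0\ge1-2\sqrt{\Gamma(b)/(v-b)}$. Thus $\Gamma$ is Lipschitz, with values in $[0,e^{-2}v]$.

The integrand vanishes outside the interval $J=\{b\in I:\tau(b)<v,\ \Gh(b)<y\}$. Almost everywhere on $J$, Lemma~\ref{lem:iron} and the AM--GM inequality give
\[
\frac{(\Gamma\Gh)'(b)}{\Gh(b)}\ge1-2\sqrt{\frac{\Gamma(b)}{v-b}}+\frac{\Gamma(b)}{\tau(b)-b}\ge1-\frac{\tau(b)-b}{v-b}=\sigma(v,b).
\]
Since $0\le\Gamma\Gh\le e^{-2}vy$ on $J$, integrating $(\Gamma\Gh)'$ over $J$ proves the lemma.
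\end{proof}

\paragraph{Discussion:}
With one item, the first inequality in \eqref{eq:sandwich} is an equality, only one agent can be displaced, and the displacing agent sets the price. \citet{CJLT26} use these facts to bound the loss by the expectation of the above integral, with $v=\max_iv_i$ and no truncation. All three facts fail with several winners. We will instead apply Lemma~\ref{lem:integral} to each agent separately, with $y=y_i(v_i)$.

\section{Value Lower Bounds for High Bidders}\label{sec:values}

The outsider faces one more opponent than agent $i$ does. We first show that the proportional cost of this handicap shrinks as the bid rises. This is our only use of log-concavity. The argument rests on the classical fact that convolution preserves log-concavity, which we verify in the form needed.

\begin{lemma}\label{lem:ratio}
For every agent $i$, the ratio $G(b)/x_i(b)$ is nondecreasing on $\{b:G(b)>0\}$.
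\end{lemma}

\begin{proof}
Let $c_r(b)=\E[\alpha_{r+N_i(b)}]$. Then $x_i=c_1$ and $G=B_ic_1+(1-B_i)c_2$, so
\[
\frac{G}{x_i}=1-(1-B_i)\Bigl(1-\frac{c_2}{c_1}\Bigr).
\]
As $c_2\le c_1$, it suffices to show that $c_2/c_1$ is nondecreasing in $b$.

For a sequence $d$ and $p\in[0,1]$, let $(T_pd)_r=(1-p)d_r+pd_{r+1}$. These operators commute, and $c(b)$ is obtained from $\alpha$ by applying $T_{1-B_j(b)}$ for each $j\ne i$. Suppose $d$ is nonnegative, nonincreasing and log-concave. Then $T_pd$ has the same properties, because
\begin{align*}
(T_pd)_r^2-(T_pd)_{r-1}(T_pd)_{r+1}={}&(1-p)^2(d_r^2-d_{r-1}d_{r+1})+p^2(d_{r+1}^2-d_rd_{r+2})\\
&+p(1-p)(d_rd_{r+1}-d_{r-1}d_{r+2}).
\end{align*}
The last term is nonnegative: either $d_{r+2}=0$, or $d_{r+2}/d_{r+1}\le d_r/d_{r-1}$. Furthermore, for $q\le p$,
\[
(T_qd)_2(T_pd)_1-(T_pd)_2(T_qd)_1=(p-q)(d_2^2-d_1d_3)\ge0 .
\]
So lowering one of the parameters $1-B_j(b)$, with the others fixed, keeps $c_1$ positive and weakly raises $c_2/c_1$. Raising $b$ weakly lowers every parameter, and we may change them one at a time.
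\end{proof}

\begin{lemma}\label{lem:value}
Let $t>\gamma$. If $(v,b)$ is an equilibrium pair of some agent and $b>\beta(t)$, then $v>t$.
\end{lemma}

\begin{proof}
Let the agent be $i$, and write $\beta=\beta(t)$. Since $b>\gamma$, Lemma~\ref{lem:basic} gives $v>b$ and $(v-b)x_i(b)\ge(v-\beta)x_i(\beta)$. As $G(\beta)>0$, Lemma~\ref{lem:ratio} turns this into
\[
(v-b)G(b)\ge(v-\beta)G(\beta).
\]
If $v\le t$, we may add $(t-v)G(b)\ge(t-v)G(\beta)$ to obtain $(t-b)G(b)\ge U(t)$. This is impossible, because $\beta$ is the largest maximizer.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:mainproof}

We start by dividing the lost welfare among the agents. For an active pair $(v,b)$ of agent $i$, let
\[
\ell_i(v,b)=\int_\gamma^v\ind{\beta(t)\ge b}\,\Bigl(\min\{x_i(\beta(t)),\,y_i(v)\}-x_i(b)\Bigr)\,dt .
\]
For all other pairs, let $\ell_i(v,b)=0$.

\begin{lemma}\label{lem:breakdown}
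$\OPT-\WELF\le\sum_i\E[\ell_i(v_i,b_i)]$.
\end{lemma}

\begin{proof}
Let $S_t=\{i:v_i>t\}$ and $D_t=\sum_{i\in S_t}(Y_i-X_i)$. Then $\OPT-\WELF=\int_0^\infty\E[D_t]\,dt$.

Suppose $t<\gamma$. Then $G(t)=0$, so almost surely every position of positive weight goes to an agent bidding above $t$. By Lemma~\ref{lem:basic}(a), these agents almost surely lie in $S_t$. Hence $\E[D_t]\le0$.

Now suppose $t>\gamma$, and let $H=\{i:b_i>\beta(t)\}$. By Lemma~\ref{lem:value}, $H\subseteq S_t$ almost surely. The agents in $H$ hold the first $|H|$ positions in the auction. The agents in $S_t$ hold the first $|S_t|$ positions in the efficient ranking. List $S_t\setminus H$ in the efficient order, and set $Z_i=\alpha_{|H|+r}$ if $i$ is the $r$th agent in this list. Then
\[
D_t=\sum_{i\in S_t\setminus H}(Z_i-X_i).
\]
For $i\in S_t\setminus H$ we have two bounds on $Z_i$. First, $N_i(\beta(t))=|H|$, so $Z_i\le\alpha_{1+N_i(\beta(t))}$. Second, the efficient rank of $i$ is at most $|H|+r$, so $Z_i\le Y_i$.

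Whether $i\in S_t\setminus H$ depends only on $(v_i,b_i)$. On this event, independence and Lemma~\ref{lem:basic}(b) give
\[
\E[Z_i\mid v_i,b_i]\le\min\{x_i(\beta(t)),\,y_i(v_i)\},\qquad \E[X_i\mid v_i,b_i]=x_i(b_i).
\]
Summing over $i$ and integrating over $t$ completes the proof.
\end{proof}

Next we bound the allocation that an agent gains by matching the outsider's bid.

\begin{lemma}\label{lem:growth}
Let $(v,b)$ be an active pair of agent $i$, and let $t\in(\gamma,v)$ satisfy $\beta(t)\ge b$. For every $y\ge0$,
\[
\min\{x_i(\beta(t)),\,y\}-x_i(b)\le\int_b^{\beta(t)}\frac{\Gh(c)\,\ind{\Gh(c)<y}}{B_i(c)\,(v-c)}\,dc .
\]
\end{lemma}

\begin{proof}
We replace $x_i$ by an envelope whose growth is controlled. For $c\in[b,\beta(t)]$, define
\[
h(c)=\sup_{c'\ge c}\,(v-c')x_i(c'),\qquad \xi(c)=\frac{h(c)}{v-c}.
\]
Then $h$ is nonincreasing and $\xi\ge x_i$. By Lemma~\ref{lem:basic}(b), $\xi(b)=x_i(b)$. We claim that
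\begin{equation}\label{eq:envelope}
\Gh(c)\le\xi(c)\le\frac{\Gh(c)}{B_i(c)}\qquad\text{for }b<c<\beta(t).
\end{equation}
Any such $c$ lies in $I$ and has $\tau(c)\le t<v$.

For the left inequality, note that $\beta(v)\ge c$. By \eqref{eq:sandwich} and Lemma~\ref{lem:iron},
\[
h(c)\ge(v-\beta(v))\,G(\beta(v))=U(v)\ge(v-c)\Gh(c).
\]

For the right inequality, let $A$ be the set of bids in $[b,c]$ that occur in equilibrium pairs of agent $i$. It contains $b$. By Lemma~\ref{lem:basic}(c), every $a\in A$ belongs to an active pair $(v',a)$ with $v'\ge v$. For $c'\ge c$,
\[
(v-a)x_i(a)-(v-c')x_i(c')=\bigl[(v'-a)x_i(a)-(v'-c')x_i(c')\bigr]+(v'-v)\bigl(x_i(c')-x_i(a)\bigr)\ge0 .
\]
Hence $h(c)\le(v-a)x_i(a)$. Using \eqref{eq:sandwich}, then the definition of $U$, and then $a\le c<\tau(c)<v$, we get
\[
B_i(a)h(c)\le(v-a)G(a)\le\frac{v-a}{\tau(c)-a}\,U(\tau(c))\le\frac{v-c}{\tau(c)-c}\,U(\tau(c))=(v-c)\Gh(c).
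\]
Almost surely $b_i\notin[b,c]\setminus A$, so $\sup_{a\in A}B_i(a)=B_i(c)$. This proves \eqref{eq:envelope}.

Now let $g=\min\{\xi,y\}$. For $c<c'$ we have $\xi(c')\le\xi(c)(v-c)/(v-c')$. Since $\beta(t)<v$, there is a constant $K$ such that $g(c)-Kc$ is nonincreasing on $[b,\beta(t)]$. So $g$ is differentiable almost everywhere, and
\[
\min\{x_i(\beta(t)),y\}-x_i(b)\le g(\beta(t))-g(b)\le\int_b^{\beta(t)}g'(c)\,dc .
\]
Where $\xi(c)\ge y$, we have $g'(c)\le0$. Where $\xi(c)<y$, we have $g'(c)\le\xi(c)/(v-c)$. The lemma now follows from the two sides of \eqref{eq:envelope}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix an agent $i$. For $c\in I$, define
\[
\psi_c(v)=\sigma(v,c)\,\Gh(c)\,\ind{\Gh(c)<y_i(v)} .
\]
This function of $v$ is nonnegative and nondecreasing, and it vanishes for $v\le\gamma$.

Insert Lemma~\ref{lem:growth}, with $y=y_i(v)$, into the definition of $\ell_i(v,b)$, and exchange the two integrals. For fixed $c$, the values $t<v$ with $\beta(t)>c$ lie in $[\tau(c),v)$. Therefore every equilibrium pair satisfies
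\[
\ell_i(v,b)\le\int_{I\cap[b,\infty)}\frac{\psi_c(v)}{B_i(c)}\,dc .
\]
Taking expectations gives
\[
\E[\ell_i(v_i,b_i)]\le\int_{\{c\in I:\,B_i(c)>0\}}\E[\psi_c(v_i)\mid b_i\le c]\,dc .
\]

If $(v,b)$ and $(v',b')$ are equilibrium pairs with $b\le c<b'$, then $\psi_c(v)\le\psi_c(v')$. Indeed, either $v\le\gamma$, or Lemma~\ref{lem:basic}(c) applies. Removing the conditioning can thus only increase the expectation. By Lemma~\ref{lem:integral},
\[
\E[\ell_i(v_i,b_i)]\le\E\Bigl[\int_I\psi_c(v_i)\,dc\Bigr]\le e^{-2}\,\E[v_i\,y_i(v_i)] .
\]
Summing over $i$ and applying Lemma~\ref{lem:breakdown} yields $\OPT-\WELF\le e^{-2}\,\OPT$.
\end{proof}

\section{Proof of Theorem~\ref{thm:multi}}\label{sec:multi}

In this section three units are for sale. Each agent has three nonincreasing marginal values and submits three nonincreasing bids. The three highest bids win and are paid. There are $n$ \emph{weak} agents and one \emph{strong} agent. The strong agent values every unit at $1$ and wins ties. We specify the bid distributions first, and then choose values that make them an equilibrium.

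\paragraph{The base instance.}
We index bids by a \emph{level} $s\in[0,1]$, and primes denote derivatives in $s$. The worst-case instance of \citet{JL23} is described by
\[
b(s)=1-(1+s)^2e^{-2s},\qquad B(s)=\frac{(1+s)^2}{4},\qquad L(s)=\frac{4e^{-2}}{1-b(s)} .
\]
Here $b(s)$ is the bid at level $s$, $B$ is the CDF of the strong agent's level, and $L$ is the CDF of the highest weak level. Direct calculation gives $b'=2s(1+s)e^{-2s}$, $L'/L=2s/(1+s)$, and $BL=e^{2s-2}$. In the limit of many weak agents, a weak agent at level $s$ has value
\[
\varphi(s)=b(s)+\tfrac12b'(s)=1-(1+s)e^{-2s}.
\]
On $[0,1]$ we have $\varphi'>0$ and $\varphi<1$. Moreover,
\begin{equation}\label{eq:base}
\int_0^1(1-\varphi)\,B\,L'\,ds=\int_0^12e^{-2}s\,ds=e^{-2}.
\end{equation}

\paragraph{The bids.}
The strong agent draws a level from $B$ and bids it on all three units. Fix smooth probability densities $w$, supported in $(2/3,1)$, and $z$, supported in $(1/3,1/2)$. Take $z$ concentrated enough that
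\begin{equation}\label{eq:bump}
\int_0^1s(1+s)\bigl(2z(s)^2-9w(s)^2\bigr)\,ds>0 .
\end{equation}
Let $\eta>0$ be small. Each weak agent independently takes one of four roles.
\begin{itemize}
\item A \emph{single}, with probability $2\eta/n$, bids on one unit at a level drawn from $z$.
\item A \emph{double}, with probability $3\eta/n$, bids on a first unit at a level drawn from $w$, and on a second at a level drawn independently from $z$.
\item A \emph{triple} bids one level on all three units. The probability of being a triple with level above $s$ is $M(s)/n$, where $M$ is chosen below.
\item With the remaining probability, the agent wants nothing.
\end{itemize}
All units not mentioned have value and bid zero.

Set $a_1=3w+2z$, $a_2=3z$, and $A_j(s)=\int_s^1a_j$. Then $a_2\le\frac32a_1$ and $A_2\le A_1$. Let $\Lambda=M+\eta A_1$. A weak agent has zero, one or two bids above level $s$ with respective probabilities
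\[
p=1-\Lambda/n,\qquad \eta(A_1-A_2)/n,\qquad \eta A_2/n .
\]
For $m\in\{n-1,n\}$, let $Q_j^m(s)$ be the probability that $m$ weak agents have at most $3-j$ bids above level $s$ in total. With $\theta_j=m\eta A_j/(np)$, we have
\begin{equation}\label{eq:Q}
Q_3^m=p^m,\qquad Q_2^m=p^m(1+\theta_1-\theta_2),\qquad Q_1^m=p^m\Bigl(1+\theta_1+\tfrac{m-1}{2m}(\theta_1-\theta_2)^2\Bigr).
\end{equation}
Write $Q^m=Q_1^m+Q_2^m+Q_3^m$. We define $\Lambda$, and hence $M$, by the equation
\begin{equation}\label{eq:indiff}
Q^n(s)=3L(s).
\end{equation}

To see that this is legitimate, put $\varepsilon=1/n$. The expressions in \eqref{eq:Q} are smooth in $(s,\Lambda,\eta,\varepsilon)$. They extend smoothly across $\varepsilon=0$, where $p^m$ becomes $e^{-\Lambda}$ and the cases $m=n-1$ and $m=n$ coincide. At $\eta=\varepsilon=0$, equation \eqref{eq:indiff} reads $e^{-\Lambda}=L$. The implicit function theorem and compactness give a solution $\Lambda$ that is jointly smooth for $s\in[0,1]$ and $(\eta,\varepsilon)$ near zero, with $\Lambda(1)=0$.

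For small $(\eta,\varepsilon)$, both $M$ and $\Lambda$ are nonincreasing. On $[1/3,1]$, their derivatives are close to $-L'/L\le-1/2$. On $[0,1/3]$, the $A_j$ are constant, $L$ increases, and $Q^n$ decreases in $\Lambda$. Also $M(1)=0$, and $\Lambda(0)/n<1$ for large $n$. So the bid distributions are well defined, and they have no atoms at positive levels.

\paragraph{The values.}
A weak agent's $j$th bid, placed at level $s>0$, wins with probability $P_j(s)=B(s)Q_j^{n-1}(s)$. Let $P=P_1+P_2+P_3$, and define
\[
t=b+b'\,\frac{P}{P'},\qquad t_j=b+b'\,\frac{P_j}{P_j'}\quad(j=1,2).
\]
A triple at level $s$ values each unit at $t(s)$. A single or double whose $j$th bid has level $s>0$ has $j$th marginal value $t_j(s)$.

At $\eta=\varepsilon=0$, each $P_j$ equals $e^{2s-2}$. For small parameters, the $P_j$ therefore have positive derivatives, and $t,t_1,t_2$ are close to $\varphi$ in $C^1[0,1]$. In particular, $t,t_1,t_2$ are increasing with values in $[0,1)$, and a double's first marginal value exceeds its second. All marginal values are thus nonincreasing, and $\OPT=3$.

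\paragraph{The equilibrium conditions.}
No agent gains by bidding above $b(1)$. For a value $v$,
\[
\bigl((v-b)P_j\bigr)'=(v-t_j)P_j',\qquad \bigl((v-b)P\bigr)'=(v-t)P' .
\]
Since $t_j$ is increasing, each bid of a single or double is optimal for its own unit, even without the constraint that bids be ordered. A zero bid is optimal for a unit of value zero. For the triples and the strong agent, we must also rule out unequal bids. We use the following lemma, proved in the appendix.

\begin{lemma}\label{lem:flat}
Let $R_1,R_2,R_3$ be positive, nondecreasing and smooth on $[0,1]$, with sum $R$. Suppose that $R_1/R$ and $(R_1+R_2)/R$ are nonincreasing. Suppose also that $(v-b)R$ is nondecreasing on $[0,s^*]$ and nonincreasing on $[s^*,1]$. Then $s_1=s_2=s_3=s^*$ maximizes $\sum_j(v-b(s_j))R_j(s_j)$ over $1\ge s_1\ge s_2\ge s_3\ge0$.
\end{lemma}

We check the two ratio conditions for $Q_j^m$, dropping the superscript. Let
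\[
d_j=-\theta_j'=\frac{m\eta}{n}\Bigl(\frac{a_j}{p}+\frac{A_j\,p'}{p^2}\Bigr).
\]
Since $p'\ge0$, we have $0\le d_2\le\frac32d_1$. Since $\theta_j=O(\eta)$, formula \eqref{eq:Q} gives, uniformly in $s$ and large $n$,
\[
\Bigl(\frac{Q}{Q_3}\Bigr)'=-2d_1+d_2+O(\eta d_1),\qquad
\Bigl(\ln\frac{Q_1}{Q_2+Q_3}\Bigr)'=-\frac{d_1+d_2}{2}+O(\eta d_1).
\]
Both are nonpositive for small $\eta$, which gives the ratio conditions.

For a triple, apply Lemma~\ref{lem:flat} with $R_j=P_j$ and $v=t(s^*)$. Losing ties at level zero only makes a weak agent's deviations less attractive. For the strong agent, apply the lemma with $R_j=Q_j^n$ and $v=1$. By \eqref{eq:indiff}, $(1-b)Q^n$ is constant, so every common level is optimal. The bids therefore form a Bayes-Nash equilibrium for all small $\eta$ and large $n$.

\paragraph{The welfare.}
Each unit won by a weak agent loses $1$ minus that agent's marginal value. Hence $\OPT-\WELF$ equals
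\[
\Delta(\eta,\varepsilon)=\int_0^1\Bigl(-M'P\,(1-t)+\eta\sum_{j=1}^2a_jP_j\,(1-t_j)\Bigr)\,ds .
\]
This is continuous at $\varepsilon=0$, so we evaluate it there. In that limit $\theta_j=\eta A_j$, $P=3BL$, and $t=\varphi$. Differentiating \eqref{eq:Q} gives
\[
3L'=Q'=-M'Q+\eta a_1Q_1+\eta a_2Q_2 .
\]
Together with \eqref{eq:base}, this yields
\[
\Delta(\eta,0)=3e^{-2}+\eta\sum_{j=1}^2\int_0^1a_jP_j\,(\varphi-t_j)\,ds .
\]
Now $P_j=e^{2s-2}\cdot3Q_j/Q$. Expanding \eqref{eq:Q} in $\eta$, we find $P_j=e^{2s-2}+O(\eta)$ and
\[
\frac{P_1'}{P_1}=2-\eta\,\frac{a_1+a_2}{3}+O(\eta^2),\qquad
\frac{P_2'}{P_2}=2+\eta\,\frac{2a_2-a_1}{3}+O(\eta^2).
\]
Also $\varphi-t_j=\frac14b'\,(P_j'/P_j-2)+O(\eta^2)$. Since $w$ and $z$ have disjoint supports,
\begin{align*}
\Delta(\eta,0)&=3e^{-2}+\frac{\eta^2}{12}\int_0^1e^{2s-2}\,b'\,\bigl(2a_2^2-2a_1a_2-a_1^2\bigr)\,ds+O(\eta^3)\\
&=3e^{-2}+\frac{\eta^2}{6e^2}\int_0^1s(1+s)\bigl(2z^2-9w^2\bigr)\,ds+O(\eta^3).
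\end{align*}
By \eqref{eq:bump}, we can fix a small $\eta>0$ with $\Delta(\eta,0)>3e^{-2}$. For all large $n$, we then have $\OPT-\WELF=\Delta(\eta,1/n)>e^{-2}\,\OPT$. This proves Theorem~\ref{thm:multi}. \qed

\appendix
\section{Deferred Proofs}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
Under any tie-breaking rule, $\tilde x_i(c)\le x_i(c)\le\tilde x_i(c')$ whenever $c<c'$. Let $u=(v-b)\tilde x_i(b)$. Bidding zero shows that $u\ge0$. For $c<v$, bidding just above $c$ shows in the limit that
\begin{equation}\label{eq:br}
u\ge(v-c)x_i(c).
\end{equation}
For $c\ge v$, this inequality is trivial.

(a) The first claim follows from $u\ge0$. If $b>\gamma$, pick $c\in(\gamma,b)$. Then $\tilde x_i(b)\ge x_i(c)\ge G(c)>0$, so $v\ge b>\gamma$.

(b) Taking $c\in(\gamma,v)$ in \eqref{eq:br} gives $u>0$. Hence $b<v$ and $\tilde x_i(b)>0$. Taking $c=b$ gives $\tilde x_i(b)=x_i(b)$, and \eqref{eq:br} becomes the stated inequality. Finally, $G(b)\ge B_i(b)x_i(b)>0$, so $b\ge\gamma$.

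(c) Since $b'>b\ge\gamma$, the pair $(v',b')$ is active. From $(v'-b')x_i(b')\ge(v'-b)x_i(b)>0$ we get $x_i(b')>x_i(b)$. Adding the best response inequalities of the two pairs gives $(v'-v)(x_i(b')-x_i(b))\ge0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:iron}]
The function $U$ is convex, and $G(\beta(t))$ is a subgradient at $t$. So $U$ is locally Lipschitz, with $U'(t)/U(t)=1/(t-\beta(t))$ almost everywhere. For $b\in I$ and almost every $t>b$,
\[
\frac{d}{dt}\ln\frac{U(t)}{t-b}=\frac1{t-\beta(t)}-\frac1{t-b}.
\]
This is negative for $t<\tau(b)$ and nonnegative for $t>\tau(b)$. Thus $U(t)/(t-b)$ is minimized at $t=\tau(b)$, which is the first claim.

Take $b<c$ in $I$ with $c<\tau(b)$. Apply the first claim at $b$ with $t=\tau(c)$, and at $c$ with $t=\tau(b)$. This gives
\[
1+\frac{c-b}{\tau(c)-c}\le\frac{\Gh(c)}{\Gh(b)}\le1+\frac{c-b}{\tau(b)-c}.
\]
By \eqref{eq:gap}, $\tau(b)-b$ is bounded away from zero on compact subsets of $I$. Hence $\Gh$ is increasing and locally Lipschitz. The same bounds give the stated derivative at every continuity point of the monotone function $\tau$.
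\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flat}]
Let $C_j=R_1+\dots+R_j$ and $g_j=((v-b)C_j)'=(v-b)C_j'-b'C_j$, with $g_0=0$. The ratio conditions say that $C_j'\le(C_j/R)R'$. Where $v\ge b(s)$, it follows that $g_j\le(C_j/R)\,g_3$. Where $v<b(s)$, we have $g_j\le0$. In both cases $g_j\le\max\{0,g_3\}$.

Given $s_1\ge s_2\ge s_3$, let $r(s)$ be the number of these levels that exceed $s$. Then
\[
\sum_j(v-b(s_j))R_j(s_j)=vR(0)+\int_0^1g_{r(s)}(s)\,ds\le vR(0)+\int_0^1\max\{0,g_3(s)\}\,ds .
\]
Since $g_3\ge0$ below $s^*$ and $g_3\le0$ above it, the right-hand side equals $(v-b(s^*))R(s^*)$.
\end{proof}

\end{document}
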